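\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amsthm,amssymb,enumerate,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\vec}[1]{\boldsymbol{#1}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\TM}{\mathsf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\rank}{rank}

\title{Deterministic Coding Against a State-Aware Adversary:\\ The Capacity Is Uncomputable}
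\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a finite memoryless channel whose random state is known non-causally to the encoder and to a jamming adversary who also knows the message. Budkuley, Dey and Prabhakaran gave a single-letter formula for the randomized coding capacity of this Gel'fand-Pinsker arbitrarily varying channel, and left its deterministic coding capacity open. We prove that no algorithm computes the deterministic capacity, even to within an arbitrarily large additive constant. The same holds for the zero-error capacity of the ordinary Gel'fand-Pinsker channel. The channels we construct have one sender, one receiver, no memory and no cost constraints. For the adversarial problem, their transition probabilities can be taken to be all $0$ or $1$, or all strictly positive. The proof reduces the halting problem to channel coding in two steps. We first turn the undecidable subgroup tests of Bowen, Chapman, Lubotzky and Vidick into finitely many decoding requirements, using the polynomial Freiman-Ruzsa theorem. We then use ranks over several prime fields to make a single memoryless adversarial channel impose all of these requirements.
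\end{abstract}

\section{Introduction}\label{sec:intro}

A sender wishes to convey a message $M$ over a memoryless channel that has two inputs besides her own. One is an independent and identically distributed (i.i.d.) state sequence $\vec S$, which she sees in advance, as in the problem of Gel'fand and Pinsker~\cite{gp}. The other is a jamming sequence $\vec J$, chosen by an adversary who sees both $M$ and $\vec S$ in advance. The receiver sees only the channel output. Budkuley, Dey and Prabhakaran~\cite{bdp} call this model the Gel'fand-Pinsker arbitrarily varying channel (GP-AVC). They showed that if the sender and the receiver share randomness hidden from the adversary, its capacity is
\begin{equation}\label{eq:bdp}
C_r=\max_{P_{U|S},\,x(\cdot,\cdot)}\ \min_{Q_{J|S}}\ \bigl(I(U;Y)-I(U;S)\bigr),\qquad |\cU|\le|\cX|^{|\cS|}.
\end{equation}
This expression can be evaluated to any desired precision. They named the capacity without shared randomness as a natural next problem. We show that this capacity cannot be computed, and so has no counterpart of~\eqref{eq:bdp}.

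Arbitrarily varying channels go back to Blackwell, Breiman and Thomasian~\cite{bbt}; see~\cite{ln} for a survey. For deterministic codes and maximum error probability, Kiefer and Wolfowitz~\cite{kw} determined when a channel without state has positive capacity, and Csisz\'ar and K\"orner~\cite{ck} found the capacity for a large class of such channels. Ahlswede~\cite{ahl70} showed that the problem contains Shannon's zero-error capacity problem~\cite{shannon}. This has been the usual explanation of its difficulty, and it is the one given in~\cite{bdp}. It does not rule out a formula, because the Shannon capacity of a graph is not known to be uncomputable~\cite{al06,bmz}. Nor does side information at the encoder always make matters worse. When the encoder knows the jamming sequence itself, the deterministic capacity has a single-letter expression~\cite{ahl86}.

Closely related is zero-error coding over the Gel'fand-Pinsker channel, where decoding must be correct for every state sequence and every possible output. Bracher and Lapidoth~\cite{bl} determined this capacity when the encoder has feedback, and showed that it can be positive with feedback and zero without. Our result covers the capacity without feedback.

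Several negative results on computability are known in information theory. The capacity of finite-state channels is uncomputable~\cite{epg,bsp}, but these results depend on memory in the channel. Boche and Deppe~\cite{bd} showed that the zero-error capacity is not computable when the transition probabilities are given as computable real numbers. There one cannot decide which probabilities vanish, an obstacle that is absent when the channel is given by a table of rationals. Li~\cite{li} proved that the solvability of network coding problems is undecidable. Bhattacharyya, Mehta and Zhao~\cite{bmz} proved that a one-shot, entanglement-assisted zero-error capacity is uncomputable. Our channels are classical, memoryless and explicitly given, and our result excludes even a coarse approximation of the capacity.

\subsection{Contribution and Organization of the Paper}

Section~\ref{sec:setup} defines the capacities, and Section~\ref{sec:results} states the results. They are as follows.
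\begin{itemize}
\item From a Turing machine we construct a GP-AVC. If the machine halts, the zero-error capacity of the channel is high. Otherwise even its $\epsilon$-capacity under average error is lower, by any prescribed number of bits (Theorem~\ref{thm:main}). The deterministic capacity of the GP-AVC and the zero-error capacity of the Gel'fand-Pinsker channel are therefore uncomputable (Corollary~\ref{cor:main}).
\item The deterministic capacity remains uncomputable when all transition probabilities are positive (Theorem~\ref{thm:positive}).
\end{itemize}

The source of undecidability is the work of Bowen, Chapman, Lubotzky and Vidick~\cite{bclv,bcv}, which builds on $\mathrm{MIP}^*=\mathrm{RE}$~\cite{mipre}. It concerns finite families of permutations that obey local rules. We translate these rules into \emph{tests} on the channel inputs (Lemma~\ref{lem:test}), and show that any encoder that nearly passes all tests must be rearranging the state sequence by such permutations. This step uses the polynomial Freiman-Ruzsa theorem of Gowers, Green, Manners and Tao~\cite{ggmt}, in the manner of Samorodnitsky's linearity test~\cite{sam}, and the linearity test of Blum, Luby and Rubinfeld~\cite{blr,bchks}.

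The tests naturally describe a compound channel with state (cf.~\cite{kelw}), in which one test is applied to the whole block. The adversary of an AVC may switch tests from symbol to symbol, and this would destroy the intended code. To prevent switching, we attach \emph{labels} to the inputs. Pairs of labels are colored by the Frankl-Wilson construction~\cite{fw}, in the version with many primes due to Alon and Lubetzky~\cite{al07}. The rank bound of Haemers~\cite{haemers} and Alon~\cite{alon} shows that labels are nearly useless against an adversary who keeps to one color. We show that labels repeated at suitable positions force the adversary to keep to one color wherever it matters.

Section~\ref{sec:proofs} proves the theorems, and Section~\ref{sec:conclusion} describes what remains open. The two lemmas are proved in the appendices.

\section{Notation and Problem Setup}\label{sec:setup}

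\subsection{Notation}

All alphabets are finite, logarithms are to base $2$, and $[n]=\{1,\dots,n\}$. Boldface letters denote sequences. A function of one symbol acts on sequences coordinatewise, and on sets by taking images. We write $d_H$ for Hamming distance and $|\vec x|$ for Hamming weight.

A Hamming ball of radius $\delta n$ over an alphabet of size $q$ has at most $2^nq^{\delta n}$ points. Hence the greedy (Gilbert-Varshamov) construction gives, for $0<\delta<1$,
\begin{equation}\label{eq:gv}
\text{at least } 2^{-n}q^{(1-\delta)n} \text{ sequences of length $n$ with pairwise distances greater than }\delta n .
\end{equation}

\subsection{The Gel'fand-Pinsker AVC}

A GP-AVC consists of alphabets $\cX,\cS,\cJ,\cY$, a state distribution $P_S$ with full support, and a memoryless channel $W(y|x,s,j)$. An algorithm receives $P_S$ and $W$ as tables of rational numbers. There are no constraints on the inputs of the sender or the adversary.

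A \emph{deterministic code} of length $n$ with $N$ messages consists of an encoder $\psi:[N]\times\cS^n\to\cX^n$ and a decoder $\phi:\cY^n\to\{0\}\cup[N]$. Its rate is $\frac1n\log N$. Since the adversary knows the message and the state, we put
\[
\mathrm{err}(m,\vec s)=\max_{\vec j\in\cJ^n}\ \sum_{\vec y:\,\phi(\vec y)\ne m}W^n\bigl(\vec y\,|\,\psi(m,\vec s),\vec s,\vec j\bigr).
\]
The maximum and the average probability of error are
\[
P_e=\max_{m}\ \mathbb E\,[\mathrm{err}(m,\vec S)],\qquad \bar P_e=\frac1N\sum_{m}\mathbb E\,[\mathrm{err}(m,\vec S)] .
\]
The first is the criterion of~\cite{bdp} with the shared randomness removed.

The \emph{deterministic capacity} $C_d$ is the supremum of the rates achievable with $P_e\to0$ as $n\to\infty$. For $0<\epsilon<1$, the \emph{$\epsilon$-capacity} $C_d(\epsilon)$ is the supremum of the rates achievable with $\bar P_e\le\epsilon$ for infinitely many $n$.

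\subsection{The Zero-Error Gel'fand-Pinsker Channel}

Let $C_0$ be the supremum of the rates of codes with $P_e=0$. Such codes can be concatenated, so
\begin{equation}\label{eq:order}
C_0\le C_d\le C_d(\epsilon).
\end{equation}
A code has $P_e=0$ exactly when it makes no error, for any state sequence, on the channel without adversary
\[
V(y|x,s)=\frac1{|\cJ|}\sum_jW(y|x,s,j).
\]
Thus $C_0$ is also the zero-error capacity of the ordinary Gel'fand-Pinsker channel $V$, without feedback.

\section{The Main Results}\label{sec:results}

\begin{theorem}[Reduction from the Halting Problem]\label{thm:main}
There is an algorithm which, given a Turing machine $\TM$ and a positive integer $K$, outputs a rational number $R$ and a GP-AVC, with uniform $P_S$ and all $W(y|x,s,j)\in\{0,1\}$, such that:
\begin{enumerate}[(i)]
\item if $\TM$ halts, then $C_0\ge R+K$;
\item if $\TM$ does not halt, then $C_d(\epsilon)\le R$ for every $\epsilon<1$.
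\end{enumerate}
\end{theorem}

The zeros of $W$ are not needed for the statement about $C_d$.

\begin{theorem}[Positive Channels]\label{thm:positive}
There is an algorithm which, given $\TM$ and $K$, outputs a rational number $R$ and a GP-AVC with all $W(y|x,s,j)>0$, such that $C_d\ge R+K$ if $\TM$ halts and $C_d\le R$ otherwise.
\end{theorem}

\begin{corollary}\label{cor:main}
Fix any constant $c>0$, and let $C$ be one of $C_0$, $C_d$ and $C_d(\epsilon)$.
\begin{enumerate}[(i)]
\item No algorithm approximates $C$ to within $c$ bits for every channel.
\item No algorithm lists, for every channel, upper bounds on $C$ whose infimum is at most $C+c$.
\item The least block length at which a zero-error code has rate at least $C_0-c$ is not bounded by any computable function of the alphabet sizes.
\end{enumerate}
\end{corollary}

\begin{remark}
Part (i) excludes every single-letter formula with computable cardinality bounds, and every multi-letter formula with a computable rate of convergence. Part (ii) shows that no computable hierarchy of converse bounds is tight for all channels, however slowly it converges.
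\end{remark}

\begin{remark}
The same channels have a single-letter capacity when there is shared randomness, by~\eqref{eq:bdp}, and a single-letter zero-error capacity when there is feedback, by~\cite{bl}. The uncomputability therefore comes from the absence of these two resources.
\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{Tests and Labels}

A \emph{test system} consists of nonempty finite sets $\cS$ and $\cU$, and of $k$ pairs of functions on $\cV=\cS\times\cU$,
\[
f_l:\cV\to\cF_l,\qquad g_l:\cV\to\cG_l,\qquad l\in[k].
\]
We call these pairs the \emph{tests}. The component $s$ of $v=(s,u)$ is its \emph{state part}. Informally, test $l$ asks that the sequence $f_l(\vec v)$ determine the sequence $g_l(\vec v)$. We use a strong and a weak form of this requirement.

A \emph{solution of length $n$} is a map $\Lambda:\cS^n\to\cU^n$ together with permutations $\pi_1,\dots,\pi_k$ of $[n]$, with the following property. For any two sequences $\vec v=(\vec s,\Lambda(\vec s))$ and $\vec v'=(\vec s',\Lambda(\vec s'))$, and all $i\in[n]$ and $l\in[k]$,
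\begin{equation}\label{eq:solution}
f_l(v_{\pi_l(i)})=f_l(v'_{\pi_l(i)})\quad\Longrightarrow\quad g_l(v_i)=g_l(v'_i).
\end{equation}

A \emph{$\gamma$-approximate solution of length $n$} is a set $\cC\subseteq\cV^n$ whose members have distinct state parts, such that
\begin{equation}\label{eq:approx}
|\cC|\ge 2^{-\gamma n}|\cS|^n
\qquad\text{and}\qquad
|(f_l,g_l)(\cC)|\le 2^{\gamma n}|\cF_l|^n\quad\text{for all }l\in[k].
\end{equation}

\begin{lemma}[Test Lemma]\label{lem:test}
There is an algorithm which, given a Turing machine $\TM$, outputs a test system and a rational $\gamma\in(0,1)$ such that:
\begin{enumerate}[(a)]
\item if $\TM$ halts, the system has a solution of some length;
\item if $\TM$ does not halt, it has no $\gamma$-approximate solution of any length $n\ge1/\gamma$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:test}. We turn to the labels. Let $p\ge2$ be an integer, let $p_1,\dots,p_k$ be distinct primes in $(p,2p]$, and let
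\[
\cT=[2^p]^{p^2},\qquad\text{so that}\qquad\log|\cT|=p^3 .
\]
Two labels $t,t'\in\cT$ are \emph{$l$-linked} if $p_l$ divides $d_H(t,t')$. Equal labels are $l$-linked for every $l$. Two tuples of labels are $l$-linked if they are $l$-linked in every position.

\begin{lemma}[Label Lemma; cf.~\cite{al07}]\label{lem:label}
\begin{enumerate}[(a)]
\item Two distinct labels are $l$-linked for at most one $l$.
\item For all $l$ and $r$, any list of more than $2^{3p^2r}$ tuples from $\cT^r$ has two entries that are $l$-linked.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app:label}.

\subsection{Proof of Theorem~\ref{thm:main}: The Reduction}

\subsubsection{The channel}

Apply Lemma~\ref{lem:test} to $\TM$. Choose $\nu\ge1$ so that each $\cG_l$ can be identified with a subset of $\F^\nu$. Add a trivial test, numbered $l=1$, with $|\cF_1|=1$ and $g_1=0$. This affects neither conclusion of the lemma. Let $k$ be the resulting number of tests, and put
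\[
\beta=\frac{\gamma}{8\nu},\qquad h=\left\lceil\frac{12(k+1)}{\gamma}\right\rceil p^2 .
\]
Search for an integer $p\ge2$ such that $(p,2p]$ contains $k$ primes and
\begin{equation}\label{eq:param}
\frac{\beta p^3}{k+1}\ge\nu h,\qquad \frac{\gamma h}4\ge K+1 .
\end{equation}
Every sufficiently large $p$ qualifies. The choice of $h$ also gives
\begin{equation}\label{eq:slack}
3p^2(k+1)\le\gamma h/4 .
\end{equation}

We now replace the test system by its $h$-th power. That is, from here on $\cS,\cU,\cF_l$ denote the $h$-fold products of the original sets, and $f_l,g_l$ act componentwise. In particular, $g_l$ takes values in $\cZ=\F^{\nu h}$. The two cases of Lemma~\ref{lem:test} become the following.
\begin{itemize}
\item If $\TM$ halts, the new system has solutions of arbitrarily large length. To get them, use $h$ copies of a solution in parallel, and place any number of these side by side.
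\item If $\TM$ does not halt, the new system has no $\gamma h$-approximate solution of length $n\ge1/\gamma$. Such a set would be a $\gamma$-approximate solution of length $hn$ for the original system.
\end{itemize}

The channel state is uniform on $\cS$, and the input alphabet is $\cX=\cU\times\cZ\times\cT^{k+1}$. We call a pair
\[
\alpha=(s,x)=(s,u,z,t)\in\cS\times\cX
\]
a \emph{letter}, and we write $v=(s,u)$. The \emph{$l$-th view} of $\alpha$ is
\[
\omega_l(\alpha)=\bigl(f_l(v),\ z+g_l(v)\bigr)\in\cF_l\times\cZ .
\]
The first view is just $z$. Two letters $\alpha,\alpha'$ are \emph{$l$-confusable} if $\omega_l(\alpha)=\omega_l(\alpha')$ and their label tuples $t,t'$ are $l$-linked. They are \emph{confusable} if this holds for some $l$. Confusability is reflexive and symmetric.

The adversary's alphabet is the set of letters, $\cJ=\cS\times\cX$. When the state and the input form the letter $\alpha$, and the adversary inputs $\alpha'$, the output is the unordered set
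\[
y=\begin{cases}\{\alpha,\alpha'\}&\text{if $\alpha$ and $\alpha'$ are confusable,}\\ \{\alpha\}&\text{otherwise.}\end{cases}
\]
Two letters can lead to the same output if and only if they are confusable. Finally, we set
\[
R=\nu h-\gamma h/2 .
\]

\subsubsection{Converse}

Suppose that $\TM$ does not halt. Take a code of length $n$ with $N\ge2^{nR}$ messages and $\bar P_e\le\epsilon$. Call a pair $(m,\vec s)$ \emph{good} if $\mathrm{err}(m,\vec s)<1/2$. Since $W$ is deterministic, $\mathrm{err}$ takes only the values $0$ and $1$. Hence
\begin{equation}\label{eq:good}
\text{at least a fraction $\theta$ of the pairs $(m,\vec s)$ are good,}
\end{equation}
with $\theta=1-\epsilon>0$. We show that~\eqref{eq:good} is impossible for fixed $\theta>0$ and large $n$.

Let $\cC_m$ be the set of letter sequences $(\vec s,\psi(m,\vec s))$ for which $(m,\vec s)$ is good. If $m\ne m'$, then $\vec\alpha\in\cC_m$ and $\vec\alpha'\in\cC_{m'}$ cannot be confusable in every coordinate. Otherwise, jamming $\vec\alpha$ with $\vec\alpha'$ and jamming $\vec\alpha'$ with $\vec\alpha$ would give the same output distribution. Under this distribution the decoder would return each of $m$ and $m'$ with probability greater than $1/2$.

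\begin{claim}\label{claim:views}
For every $l\in[k]$, we have $\sum_m|\omega_l(\cC_m)|\le2^{\gamma hn/4}\,|\cF_l|^n|\cZ|^n$.
\end{claim}
\begin{IEEEproof}
Fix a sequence in $(\cF_l\times\cZ)^n$. From each $\cC_m$ that has a member with this $l$-th view, pick one such member. No two of the chosen members have $l$-linked labels, since they would then be $l$-confusable in every coordinate. By Lemma~\ref{lem:label}(b) with $r=(k+1)n$, and by~\eqref{eq:slack}, at most $2^{\gamma hn/4}$ members were chosen. Now sum over the sequences in $(\cF_l\times\cZ)^n$.
\end{IEEEproof}

By~\eqref{eq:good}, at least $\theta N/2$ messages satisfy $|\cC_m|\ge\frac\theta2|\cS|^n$. Divide the inequality of Claim~\ref{claim:views} by $|\cF_l|^n$, sum over $l$, and average over these messages. We find one of them, say $m$, such that
\begin{equation}\label{eq:onemessage}
|\omega_l(\cC_m)|\le A\,|\cF_l|^n\quad\text{for all }l,\qquad\text{where}\quad A=\frac{2k}{\theta}\,2^{3\gamma hn/4}.
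\end{equation}
Here we used $|\cZ|^n/N\le2^{\gamma hn/2}$.

For $l=1$, \eqref{eq:onemessage} says that $\vec z$ takes at most $A$ values on $\cC_m$. Keep the members with the most frequent value, and let $\cC\subseteq\cV^n$ be the set of their $\vec v$-parts. These have distinct state parts, and $|\cC|\ge\theta|\cS|^n/(2A)$. Once $\vec z$ is fixed, the $l$-th view determines $(f_l,g_l)$. Hence $|(f_l,g_l)(\cC)|\le A|\cF_l|^n$ for all $l$.

For large $n$ we have $2A/\theta\le2^{\gamma hn}$. Then $\cC$ is a $\gamma h$-approximate solution, which is a contradiction. This proves part (ii).

\subsubsection{Achievability}

Suppose that $\TM$ halts, and let $(\Lambda,\pi_1,\dots,\pi_k)$ be a solution of length $n$.

\noindent\emph{Code construction:} We assign to each message a pair $(\vec z,\vec\tau)\in\cZ^n\times\cT^n$ so that, for the pairs $(\vec z,\vec\tau)$ and $(\vec z',\vec\tau')$ of any two distinct messages,
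\begin{itemize}
\item $\vec z$ and $\vec z'$ differ in more than $2\beta n$ positions;
\item $\vec\tau$ and $\vec\tau'$ agree in fewer than $\beta n/(k+1)$ positions.
\end{itemize}
By~\eqref{eq:gv} and~\eqref{eq:param}, this is possible at rate
\[
\min\Bigl\{(1-2\beta)\nu h,\ \frac{\beta p^3}{k+1}\Bigr\}-1=R+\frac{\gamma h}4-1\ \ge\ R+K .
\]

\noindent\emph{Encoding:} Given a message with pair $(\vec z,\vec\tau)$ and the state $\vec s$, the encoder computes $\vec u=\Lambda(\vec s)$ and sends
\[
x_i=\bigl(u_i,\ z_i,\ (\tau_i,\tau_{\pi_1(i)},\dots,\tau_{\pi_k(i)})\bigr),\qquad i\in[n].
\]

\noindent\emph{Decoding:} The decoder returns the unique message that could have led to the output under some state sequence and some jamming sequence. It declares an error if there is more than one.

\noindent\emph{Probability of error analysis:} The following claim shows that there is never more than one.

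\begin{claim}\label{claim:distance}
Let $\vec\alpha$ and $\vec\alpha'$ be the letter sequences of two distinct messages, under arbitrary state sequences $\vec s$ and $\vec s'$. Then $\alpha_i$ and $\alpha'_i$ are not confusable for more than $\beta n/(k+1)$ indices $i$.
\end{claim}
\begin{IEEEproof}
Let $I$ be the set of indices at which the letters are not confusable. Call $i$ \emph{regular} if none of $i,\pi_1(i),\dots,\pi_k(i)$ lies in $I$ or is a position where $\vec\tau$ and $\vec\tau'$ agree. Since the $\pi_l$ are permutations, fewer than $(k+1)|I|+\beta n$ indices are not regular.

Let $i$ be regular. The letters at $i$ are $l$-confusable for some $l$. Put $i^*=\pi_l(i)$. The letters at $i^*$ are $l'$-confusable for some $l'$. The labels $\tau_{i^*}$ and $\tau'_{i^*}$ are distinct, and they occur as corresponding components both at $i$ and at $i^*$. So they are both $l$-linked and $l'$-linked, and Lemma~\ref{lem:label}(a) gives $l'=l$.

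The $l$-th views therefore agree at both indices. Agreement at $i^*$ gives $f_l(v_{i^*})=f_l(v'_{i^*})$, and then $g_l(v_i)=g_l(v'_i)$ by~\eqref{eq:solution}. Agreement at $i$ gives $z_i+g_l(v_i)=z'_i+g_l(v'_i)$. Hence $z_i=z'_i$ at every regular index, and
\[
2\beta n<d_H(\vec z,\vec z')<(k+1)|I|+\beta n .
\]
\end{IEEEproof}

The code thus has $P_e=0$, and $C_0\ge R+K$. This proves part (i) and completes the proof of Theorem~\ref{thm:main}.

\subsection{Proof of Theorem~\ref{thm:positive}: Positive Channels}

Take the channel above and put $\eta=\beta/(4(k+1))$. Independently at each use, replace its output with probability $\eta$ by a uniformly random output symbol. All transition probabilities are now positive.

\subsubsection{Converse}
If $P_e\le1/4$, then~\eqref{eq:good} holds with $\theta=1/2$ by Markov's inequality. Sequences that are confusable in every coordinate can still be jammed to the same output distribution. The rest of the converse is unchanged, so $C_d\le R$ when $\TM$ does not halt.

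\subsubsection{Achievability}
Use the same encoder. The decoder now looks for a message with a possible noiseless output within Hamming distance $2\eta n$ of the received sequence. The transmitted message qualifies with probability tending to $1$, uniformly in the message, the state and the jamming sequence. If two messages qualified, two of their letter sequences would be confusable outside at most $4\eta n=\beta n/(k+1)$ coordinates, contrary to Claim~\ref{claim:distance}.

The lengths of our solutions include all multiples of a fixed integer. Other lengths are obtained by adding a bounded number of unused symbols. Hence $C_d\ge R+K$ when $\TM$ halts.

\subsection{Proof of Corollary~\ref{cor:main}}

Apply Theorem~\ref{thm:main} with $K>2c$, and recall~\eqref{eq:order}. An approximation as in (i) would decide whether $\TM$ halts. A list as in (ii) would contain a number below $R+K$ exactly when $\TM$ does not halt, so the non-halting machines could be enumerated. A bound as in (iii) would let us approximate $C_0$ to within $c$ by searching through all codes up to that length, contrary to (i).

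\section{Discussion and Conclusion}\label{sec:conclusion}

Removing the shared randomness from the GP-AVC turns a capacity with a single-letter formula into one that no algorithm can approximate. The same is true of removing feedback from the zero-error Gel'fand-Pinsker channel. Exact characterizations for these two problems can exist only for restricted classes of channels.

We have not shown that the Shannon capacity of a graph is uncomputable, and our method does not reach that problem. Our channel imitates a family of channels, one for each test. Without a state, the zero-error capacity of a family decouples into those of its members, type by type, by a theorem of Gargano, K\"orner and Vaccaro~\cite{gkv}. The state is what makes our tests interact. For a single message, the encoder must respond to a constant fraction of all state sequences while keeping every view small.

Our alphabets grow with the machine $\TM$. We do not know whether some fixed channel has a capacity that is an uncomputable real number, or whether approximation to within a constant factor is also impossible. The deterministic capacity of the Gaussian dirty paper AVC of~\cite{bdp} is not addressed here.

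\appendices

\section{Proof of Lemma~\ref{lem:test}}\label{app:test}

\subsection{Results Used}

Let $F$ be the free group on a finite set $\Sigma$. An \emph{action} of $F$ on $[n]$ is a homomorphism $w\mapsto\sigma_w$ into the permutations of $[n]$. Given a finite set $B\subset F$ and a family $\cA$ of subsets of $B$, call a point $i\in[n]$ \emph{accepted} if
\[
\{w\in B:\sigma_w(i)=i\}\in\cA .
\]

\begin{fact}[{\cite[Main Theorem II and Section 7]{bclv}, \cite[Theorem 1.1]{bcv}}]\label{fact:al}
There is an algorithm which, given $\TM$, outputs $\Sigma$, $B$, $\cA$ and a rational $\lambda>0$ with the following properties. If $\TM$ halts, there is an action on some $[n]$ in which every point is accepted. If $\TM$ does not halt, then in every action on every $[n]$, at most $(1-\lambda)n$ points are accepted.
\end{fact}

In~\cite{bclv} the result is stated for a \emph{subgroup test}, which draws one of finitely many challenges at random and applies it to the stabilizer of a random point. Each challenge inspects finitely many words. We let $B$ contain all these words, and accept a point if it passes every challenge of positive probability. This preserves a perfect action and cannot raise the acceptance probability of any action. By enlarging $B$ and ignoring the added words, we may assume that $B$ is the set of all words of length at most some positive integer. We denote the identity of $F$ by $1$.

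For a nonempty set $A\subseteq\F^r$, let $E(A)$ be the number of solutions of $x_1+x_2=x_3+x_4$ in $A$.

\begin{fact}\label{fact:pfr}
There is an absolute constant $c_0$ with the following property. If $Q\ge2$ and $E(A)\ge|A|^3/Q$, then there is a subspace $H$ with $|H|\le|A|$, some coset of which contains at least $Q^{-c_0}|A|$ elements of $A$.
\end{fact}

Indeed, the Balog-Szemer\'edi-Gowers theorem~\cite[Section 2.5]{tv} gives $A_0\subseteq A$ with $|A_0|\ge Q^{-O(1)}|A|$ and $|A_0+A_0|\le Q^{O(1)}|A_0|$. By~\cite[Theorem 1.2]{ggmt}, such a set is covered by $Q^{O(1)}$ cosets of a subspace of size at most $|A_0|$.

\begin{fact}[\cite{blr,bchks}]\label{fact:blr}
If $f:\F^n\to\F$ violates $f(\vec x+\vec x')=f(\vec x)+f(\vec x')$ for a fraction $\delta$ of all pairs, then $f$ differs from a linear function on at most a fraction $\delta$ of $\F^n$.
\end{fact}

\subsection{The Test System}

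Consider tuples
\[
v=(a_w,b_w,e_w,\chi_w)_{w\in B},\qquad a_w,b_w,e_w\in\F,\quad\chi_w\in\F^{|B|} .
\]
We abbreviate $a_1,b_1,e_1,\chi_1$ to $a,b,e,\chi$, and write $\chi_w^{(r)}$ for the $r$-th bit of $\chi_w$. Put $\kappa(v)=\{w\in B:\chi_w=\chi\}$. Let $\cV$ be the set of tuples such that
\begin{equation}\label{eq:local}
\kappa(v)\in\cA,\qquad\text{and}\qquad e_w=e\ \text{ for all }w\in\kappa(v).
\end{equation}
The state part is $s=(a,b,e)\in\cS=\F^3$. The conditions~\eqref{eq:local} involve only $u=(a_w+a,\,b_w+b,\,e_w+e,\,\chi_w)_{w\in B}$. So $\cV$ has the required form $\cS\times\cU$.\footnote{If $\cV$ is empty, the construction in the next subsection shows that $\TM$ does not halt. The algorithm then outputs the system with $\cS=\F$, $|\cU|=1$ and the single test $|\cF_1|=1$, $g_1(s,u)=s$. This system has no $\frac13$-approximate solution.}

The tests are listed below. Here $w$ ranges over $B$, the word $w'\in B$ is arbitrary subject to $w'w\in B$, and $r\in[|B|]$.
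\[
\begin{array}{llll}
 & f & g & |\cF|\\[2pt]
\text{(T0)} & \text{constant} & (\chi_w)_{w\in B} & 1\\
\text{(T1)} & a & a_w & 2\\
\text{(T1$'$)} & b & b_w & 2\\
\text{(T2)} & b+a_{w'} & b_w+a_{w'w} & 2\\
\text{(T3)} & b+\chi^{(r)}a & b_w+\chi_w^{(r)}a_w & 2\\
\text{(T4)} & (e,\ b+ea)\quad & (e_w,\ b_w+e_wa_w)\quad & 4
\end{array}
\]

\subsection{Proof of Part (a)}

Let $\sigma$ be an action on $[n]$ in which every point is accepted. Join $i$ to $\sigma_w(i)$ whenever $w\in B$ and $\sigma_w(i)\ne i$. Since $B$ is closed under inverses, this graph has maximum degree less than $|B|$. It therefore has a proper coloring $\chi^*:[n]\to\F^{|B|}$.

Given a state sequence $(\vec a,\vec b,\vec e)$, define
\[
v_i=\bigl(\vec a(\sigma_w(i)),\ \vec b(\sigma_w(i)),\ \vec e(\sigma_w(i)),\ \chi^*(\sigma_w(i))\bigr)_{w\in B},
\]
where $\vec a(i)$ denotes the $i$-th entry of $\vec a$. Then $\kappa(v_i)=\{w\in B:\sigma_w(i)=i\}$, so~\eqref{eq:local} holds. In (T0), $g(v_i)$ does not depend on the state. In every other test, $g(v_i)=f(v_{\sigma_w(i)})$. Thus~\eqref{eq:solution} holds, with the identity permutation for (T0) and with $\sigma_w$ for the other tests.

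\subsection{Proof of Part (b)}

Let $\gamma\in(0,1)$, and let $\cC$ be a $\gamma$-approximate solution of length $n\ge1/\gamma$. We construct an action on $[n]$ in which all but $O(\sqrt\gamma\,n)$ points are accepted. Throughout, the constants implied by $O(\cdot)$ are computable from $|B|$. The algorithm can therefore choose $\gamma$ so that this number is less than $\lambda n$, and part (b) then follows from Fact~\ref{fact:al}.

We call the members of $\cC$ \emph{codewords}. A codeword consists of vectors $\vec a_w,\vec b_w,\vec e_w,\vec\chi_w^{(r)}\in\F^n$, and it is determined by $(\vec a,\vec b,\vec e)$. A subset of $\cC$ is \emph{dense} if it has at least $2^{3n-O(\gamma n)}$ codewords. We replace $\cC$ by a dense subset a number of times that is bounded in terms of $|B|$. The image bounds in~\eqref{eq:approx} survive these steps. Since $\gamma n\ge1$, discarding half of the codewords preserves density.

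By (T0) and the pigeonhole principle, we may assume that each $\vec\chi_w$ is the same for all codewords.

\begin{claim}\label{claim:linear}
After passing to a dense subset, there are $n\times n$ matrices $M_w,N_w$ over $\F$, with $M_1=N_1=I$, such that $\vec a_w+M_w\vec a$ and $\vec b_w+N_w\vec b$ are the same for all codewords.
\end{claim}
\begin{IEEEproof}
Fix $w\ne1$. Let $A,A',A''\subseteq\F^{2n}$ be the sets of values that $(\vec a,\vec a_w)$, $(\vec b,\vec b_w)$ and their sum take on $\cC$. By (T1), (T1$'$), and (T2) with $w'=1$, each has size at most $2^{(1+\gamma)n}$. Delete from $A$ every value taken by fewer than $|\cC|/(2|A|)$ codewords, and delete these codewords as well. At least half of the codewords remain, and each remaining element of $A$ belongs to at least $2^{2n-O(\gamma n)}$ of them.

At most $2^n$ codewords share a value of $(\vec a,\vec b)$. So at least $2^{2n-O(\gamma n)}$ pairs $(x,x')\in A\times A'$ satisfy $x+x'\in A''$. By the Cauchy-Schwarz inequality, the equation $x_1+x_1'=x_2+x_2'$ has at least $2^{3n-O(\gamma n)}$ solutions with $x_1,x_2\in A$ and $x_1',x_2'\in A'$. Write it as $x_1+x_2=x_1'+x_2'$. A second use of Cauchy-Schwarz bounds the number of solutions by
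\[
\sqrt{E(A)E(A')}\le\sqrt{E(A)\,|A'|^3}.
\]
Hence $E(A)\ge2^{3n-O(\gamma n)}$. It follows that $|A|\ge2^{n-O(\gamma n)}$ and $E(A)\ge2^{-O(\gamma n)}|A|^3$.

Fact~\ref{fact:pfr} gives a subspace $H$ of dimension at most $(1+\gamma)n$ with a coset that contains $2^{n-O(\gamma n)}$ elements of $A$. Keep the codewords for which $(\vec a,\vec a_w)$ lies in this coset. They form a dense set, on which $\vec a$ must take at least $2^{n-O(\gamma n)}$ values. So the projection of $H$ to its first $n$ coordinates has dimension $n-O(\gamma n)$, and its kernel has dimension $O(\gamma n)$.

Choose $M_w$ so that $(\vec x,M_w\vec x)\in H$ for all $\vec x$ in this projection. Then $\vec a_w+M_w\vec a$ takes at most $2^{O(\gamma n)}$ values, and we keep the most frequent one. Repeat the argument with the roles of $a$ and $b$ exchanged, and then for each $w$ in turn.
\end{IEEEproof}

We write $X\approx Y$ for matrices if $\rank(X+Y)=O(\sqrt\gamma\,n)$. For vectors, and for permutations of $[n]$, we write $\approx$ if they differ in $O(\sqrt\gamma\,n)$ positions. These relations are transitive and are preserved by sums and products, as long as they are used a bounded number of times. Let $D(\vec x)$ be the diagonal matrix with diagonal $\vec x$.

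\begin{claim}\label{claim:rank}
After passing to a dense subset, the following hold for all $w,w',r$ as in the list of tests, and for every codeword:
\begin{align}
M_{w'w}&\approx M_wM_{w'},\label{eq:r1}\\
D(\vec\chi_w^{(r)})M_w&\approx M_wD(\vec\chi^{(r)}),\label{eq:r2}\\
D(\vec e_w)M_w&\approx M_wD(\vec e).\label{eq:r3}
\end{align}
\end{claim}
\begin{IEEEproof}
For any matrices $X,Y$, the linear map
\begin{equation}\label{eq:map}
(\vec a,\vec b)\longmapsto(\vec b+X\vec a,\ N_w\vec b+Y\vec a)
\end{equation}
has a kernel of dimension $n-\rho$, where $\rho=\rank(Y+N_wX)$.

By Claim~\ref{claim:linear}, the pair $(f,g)$ in (T2) equals~\eqref{eq:map} up to an additive constant, with $X=M_{w'}$ and $Y=M_{w'w}$. The same is true in (T3), with $X=D(\vec\chi^{(r)})$ and $Y=D(\vec\chi_w^{(r)})M_w$. In either test, allowing for the choice of $\vec e$, each value of $(f,g)$ is taken by at most $2^{2n-\rho}$ codewords. Thus $|\cC|\le2^{(1+\gamma)n}2^{2n-\rho}$, and $\rho=O(\gamma n)$. Taking (T2) with $w'=1$ gives $N_w\approx M_w$. The remaining cases then give~\eqref{eq:r1} and~\eqref{eq:r2}.

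In (T4), the value of $(f,g)$ includes $\vec e$ and $\vec e_w$. Once these are fixed, the other two components equal~\eqref{eq:map} up to a constant, with $X=D(\vec e)$ and $Y=D(\vec e_w)M_w$. So $\rho$ now depends on the codeword, but only through the value of $(f,g)$, and that value is taken by at most $2^{n-\rho}$ codewords. Therefore
\[
\sum_{\text{codewords}}2^{\rho}\le2^n\,|(f,g)(\cC)|\le2^{(3+\gamma)n}.
\]
By Markov's inequality, $\rho=O(\gamma n)$ for at least half of the codewords. Keep these, and repeat for each $w$. This gives~\eqref{eq:r3}.
\end{IEEEproof}

Taking $w'=w^{-1}$ in~\eqref{eq:r1} shows that $M_w$ has rank $n-O(\sqrt\gamma\,n)$. Hence, for every $\vec x\in\F^n$,
\begin{equation}\label{eq:weight}
\rank\bigl(D(\vec x)M_w\bigr)\ \text{ and }\ \rank\bigl(M_wD(\vec x)\bigr)\ \text{ are both within $O(\sqrt\gamma\,n)$ of }|\vec x| .
\end{equation}
In particular, $D(\vec x)M_w\approx D(\vec x')M_w$ implies $\vec x\approx\vec x'$. Define
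\[
Z_w=\{i\in[n]:\vec\chi_w(i)=\vec\chi(i)\}.
\]
By~\eqref{eq:local}, the vectors $\vec e_w$ and $\vec e$ of every codeword agree on $Z_w$.

\begin{claim}\label{claim:perm}
For each $w\in B$ there is a permutation $\pi_w$ of $[n]$ with the following properties. Put $(P_w\vec x)(i)=\vec x(\pi_w(i))$. Then, for every $\vec x\in\F^n$,
\begin{equation}\label{eq:p1}
D(P_w\vec x)M_w\approx M_wD(\vec x),
\end{equation}
and $P_w\vec x$ agrees with $\vec x$ at all but $O(\sqrt\gamma\,n)$ positions of $Z_w$.
\end{claim}
\begin{IEEEproof}
Let $\cE$ be the set of values of $\vec e$ on $\cC$. It has at least $2^{n-O(\gamma n)}$ elements. Let $\mu$ be the mean Hamming distance from a uniform $\vec\xi\in\F^n$ to $\cE$. The bounded differences inequality~\cite{mcd} gives $2^{-n}|\cE|\le\exp(-2\mu^2/n)$, so $\mu=O(\sqrt\gamma\,n)$.

Given $\vec x$, there is thus a $\vec\xi$ such that both $\vec\xi$ and $\vec\xi+\vec x$ are within $2\mu$ of $\cE$. So there are two codewords with $\vec x\approx\vec e+\vec e'$. Fix such a pair for each $\vec x$, and put $\varphi(\vec x)=\vec e_w+\vec e'_w$. Then $\varphi(\vec x)$ agrees with $\vec x$ at all but $O(\sqrt\gamma\,n)$ positions of $Z_w$. By~\eqref{eq:r3},
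\[
D(\varphi(\vec x))M_w\approx M_wD(\vec x).
\]
It remains to find a permutation matrix $P_w$ with $P_w\vec x\approx\varphi(\vec x)$ for every $\vec x$.

By the last display and~\eqref{eq:weight}, for all $\vec x$ and $\vec x'$,
\[
\bigl||\varphi(\vec x)|-|\vec x|\bigr|=O(\sqrt\gamma\,n),\qquad\varphi(\vec x+\vec x')\approx\varphi(\vec x)+\varphi(\vec x').
\]
Apply Fact~\ref{fact:blr} to each coordinate of $\varphi$, and sum over the coordinates. This gives a matrix $L$ such that $\Delta(\vec\xi)=\varphi(\vec\xi)+L\vec\xi$ has mean weight $O(\sqrt\gamma\,n)$ for uniform $\vec\xi$. Also, $\Delta(\vec x)\approx\Delta(\vec\xi)+\Delta(\vec x+\vec\xi)$ for all $\vec x$ and $\vec\xi$. Averaging over $\vec\xi$ shows that $L\vec x\approx\varphi(\vec x)$ for every $\vec x$. Consequently, for some $\delta=O(\sqrt\gamma)$,
\begin{equation}\label{eq:isometry}
\bigl||L\vec x|-|\vec x|\bigr|\le\delta n\qquad\text{for all }\vec x\in\F^n .
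\end{equation}

Let $\theta_0$ be the fraction of zero rows of $L$, and $\theta_2$ the fraction of rows of weight at least $2$. Averaging~\eqref{eq:isometry} over uniform $\vec x$ gives $\theta_0\le2\delta$. Next, let $\vec x$ have independent entries equal to $1$ with probability $1/4$. A row of weight $d$ then produces a $1$ with probability $(1-2^{-d})/2$. Averaging~\eqref{eq:isometry} again gives
\[
\tfrac14(1-\theta_0-\theta_2)+\tfrac38\theta_2\le\tfrac14+\delta,\qquad\text{so}\qquad\theta_2\le12\delta .
\]
Finally, let $\vec x$ be the indicator of the columns in which no row of weight one has its nonzero entry. Then $|L\vec x|\le\theta_2n$, so $|\vec x|\le13\delta n$. Thus $L$ has at least $(1-13\delta)n$ distinct rows of weight one. Let $P_w$ be a permutation matrix that agrees with $L$ in these rows. Then $P_w\vec x\approx L\vec x\approx\varphi(\vec x)$ for every $\vec x$.
\end{IEEEproof}

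We can now construct the action. We use the following observation twice. If two permutations differ at $d$ points of a set $Z$, then their compositions with a uniformly random $\vec x\in\F^n$ differ at $d/2$ points of $Z$ on average.

Let $w,w',w'w\in B$. By~\eqref{eq:r1} and~\eqref{eq:p1}, for every $\vec x$,
\[
D(P_{w'w}\vec x)M_{w'w}\approx M_{w'w}D(\vec x)\approx M_wM_{w'}D(\vec x)\approx D(P_wP_{w'}\vec x)M_wM_{w'}\approx D(P_wP_{w'}\vec x)M_{w'w}.
\]
Hence $P_{w'w}\vec x\approx P_wP_{w'}\vec x$. Since $(P_wP_{w'}\vec x)(i)=\vec x(\pi_{w'}(\pi_w(i)))$, the observation gives
\[
\pi_{w'w}\approx\pi_{w'}\circ\pi_w .
\]
In particular, $\pi_1\approx\mathrm{id}$ and $\pi_{w^{-1}}\approx\pi_w^{-1}$. Let $\sigma$ be the action defined by $\sigma_w=\pi_w$ for the generators $w\in\Sigma$. Induction on word length shows that $\sigma_w\approx\pi_w$ for all $w\in B$.

It remains to identify the fixed points. By Claim~\ref{claim:perm} and the observation, $\pi_w$ fixes all but $O(\sqrt\gamma\,n)$ points of $Z_w$. On the other hand, \eqref{eq:r2} and~\eqref{eq:p1} give $\vec\chi_w^{(r)}\approx P_w\vec\chi^{(r)}$ for every $r$. So $\vec\chi_w(i)=\vec\chi(\pi_w(i))$ for all but $O(\sqrt\gamma\,n)$ points $i$. If such a point lies outside $Z_w$, then $\vec\chi(\pi_w(i))\ne\vec\chi(i)$, and $\pi_w$ moves it.

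Take any codeword $\vec v$. We have shown that, for all but $O(\sqrt\gamma\,n)$ points $i$,
\[
\{w\in B:\sigma_w(i)=i\}=\{w\in B:i\in Z_w\}=\kappa(v_i).
\]
This set belongs to $\cA$ by~\eqref{eq:local}, so all these points are accepted. This completes the proof of Lemma~\ref{lem:test}.

\section{Proof of Lemma~\ref{lem:label}}\label{app:label}

Distinct labels satisfy $0<d_H(t,t')\le p^2$, whereas a product of two of the primes exceeds $p^2$. This proves (a).

For (b), let $J$ be the $\cT\times\cT$ matrix over $\mathbb F_{p_l}$ with entries
\[
J(t,t')=1-d_H(t,t')^{p_l-1}.
\]
By Fermat's little theorem, $J(t,t')$ is $1$ if $t$ and $t'$ are $l$-linked, and $0$ otherwise. Substitute $d_H(t,t')=p^2-\sum_i\mathbf 1\{t_i=t'_i\}$ and expand. This writes $J$ as a linear combination of the matrices $\prod_{i\in I}\mathbf 1\{t_i=t'_i\}$, where $I\subseteq[p^2]$ and $|I|<2p$. There are at most $2^{p^2}$ such matrices, and each has rank $2^{p|I|}\le2^{2p^2}$. Hence $\rank J\le2^{3p^2}$ and $\rank J^{\otimes r}\le2^{3p^2r}$.

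If no two entries of a list are $l$-linked, then its entries are distinct and index an identity submatrix of $J^{\otimes r}$. The length of the list is therefore at most $2^{3p^2r}$.

\end{document}
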